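\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Conf}{\mathcal{C}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\HBM}{H^{\mathrm{BM}}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\lct}{\mathrm{lct}}
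\newcommand{\eps}{\varepsilon}

\title{The multiplicative Arc-Floer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Arc-Floer conjecture compares the contact loci of a hypersurface singularity with the Floer homology groups of the iterates of its monodromy. We define a product on the Borel--Moore homology of the contact loci by letting arcs collide, and we prove that the resulting ring is isomorphic to the Floer homology ring with its pair-of-pants product. The result holds over $\Z$, in every dimension, and for singularities that need not be isolated.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\C\{z_0,\dots,z_n\}$, $n\ge1$, be a nonzero power series that vanishes at the origin. We consider two sequences of invariants of $f$, both indexed by an integer $m\geq 1$. The first consists of the \emph{restricted contact loci}
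\[
\X_m=\{\gamma\in(t\C[t]/t^{m+1})^{n+1}\mid f(\gamma)\equiv t^m \bmod t^{m+1}\}.
\]
The second comes from the Milnor fibration $f:\{|x|\le\eps,\ |f(x)|=\delta\}\to\delta\mathbb S^1$, where $0<\delta\ll\eps\ll1$. Its fibers are Liouville domains, and the iterates of its symplectic monodromy $\varphi$ have fixed-point Floer homology groups $\HF_\bullet(\varphi^m,+)$. For isolated singularities these groups are defined in \cite{Se01,Mc19,FP}. Section \ref{sec:floer} contains a definition that applies to every $f$.

For isolated singularities, the Arc-Floer conjecture of Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN} predicts that the Floer cohomology of $\varphi^m$ is the compactly supported cohomology of $\X_m$, up to a shift. The closest earlier work is the following.
\begin{enumerate}
\item The Euler characteristics agree up to sign \cite{DL}, and the two sides have spectral sequences with matching first pages \cite{Mc19,BFLN}. The case where $m$ is the multiplicity of $f$ is settled in \cite{BFLN}.
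\item De la Bodega and de Lorenzo Poza \cite{BL} proved the conjecture for reduced plane curves by computing both sides.
\item De Lorenzo Poza and Huang \cite{LH} proved it for semihomogeneous singularities, under conditions on the degree.
\item McLean \cite{Mc20} has announced a proof for isolated singularities, based on a jet version of the Piunikhin--Salamon--Schwarz (PSS) map and a filtration argument.
\end{enumerate}

These results compare groups, one value of $m$ at a time. The Floer side has more structure. It carries the pair-of-pants product
\[
\HF_{j_1}(\varphi^{m_1},+)\otimes\HF_{j_2}(\varphi^{m_2},+)\longrightarrow\HF_{j_1+j_2-n}(\varphi^{m_1+m_2},+).
\]
More generally, for $\mm=(m_1,\dots,m_r)$ there is a space $\Conf_\mm$ of framed configurations of $r$ points in $\C$ (Definition \ref{def:conf}), and every class in $H_\bullet(\Conf_\mm)$ gives an operation with $r$ inputs. Budur points out in the introduction of \cite{Bu} that the conjecture calls for a pair-of-pants product on contact loci, and that this product is hard to guess from the available computations. In Section \ref{sec:contact} we construct a \emph{fusion operation} on the contact loci for every class in $H_\bullet(\Conf_\mm)$, and in particular a fusion product $*$. Our main result identifies the two structures.

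\begin{theorem}\label{main}
Let $f\in\C\{z_0,\dots,z_n\}$ be nonzero, with $f(0)=0$. There are isomorphisms
\[
\Psi_m:\HBM_{\bullet+n(2m+1)}(\X_m;\Z)\xrightarrow{\ \sim\ }\HF_\bullet(\varphi^m,+),\qquad m\ge1,
\]
which take the fusion operation of every class in every $H_\bullet(\Conf_\mm;\Z)$ to the Floer operation of the same class. In particular,
\[
\Big(\bigoplus_{m\ge1}\HBM_{\bullet+n(2m+1)}(\X_m;\Z),\ *\Big)\ \cong\ \Big(\bigoplus_{m\ge1}\HF_\bullet(\varphi^m,+),\ \text{pair-of-pants}\Big)
\]
as bigraded rings without unit.
\end{theorem}

The case $r=1$ says that $\Psi_m$ is equivariant for the group $\bmu_m$ of $m$-th roots of unity. For $r=2$, the classes of degree one give bracket operations. The additive statement is proved along the way, and we do not use the results listed above for it.

\begin{remark}
Over $\Z$, Floer homology corresponds to Borel--Moore homology. By universal coefficients, Theorem \ref{main} gives $H_c^{\bullet+n(2m+1)}(\X_m;\Z)\cong\HF^\bullet(\varphi^m,+)$ for the dual complex. For reduced plane curves the groups are free, so this recovers \cite[Theorem 1.1]{BL}, with the same shift. Theorem \ref{main} concerns operations on homology. We do not prove an equivalence of algebras over a chain-level operad.
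\end{remark}

The fusion product takes effective algebraic cycles to effective algebraic cycles. This has a symplectic consequence. Write $\lct$ for the log canonical threshold of $f$ at the origin.

\begin{corollary}\label{positivity}
The groups $\HF_{n+2m(1-\lct)}(\varphi^m,+)$ with $m\cdot\lct\in\Z$ form a subring. It has a $\Z$-basis indexed by the irreducible components of the $\X_m$ of dimension $(n+1)(m+1)-m\cdot\lct-1$, and its structure constants in this basis are nonnegative. If $\lct$ is computed by a divisor centered at the origin, for instance if the singularity is isolated and $\lct<1$, then this subring contains an element that is not nilpotent.
\end{corollary}

Three ideas are borrowed. Colliding formal loops goes back to Kapranov and Vasserot \cite{KV}, and Budur \cite{Bu} combined it with Borel--Moore specialization to define a product for smooth affine varieties; Section \ref{sec:contact} adapts this to contact loci. Evaluating jets of Floer planes is McLean's proposal \cite{Mc20}. The pattern of the cobordism arguments is that of \cite{PSS}. Our main tool is an extension of the Floer equation to a semilinear equation for maps into $\C^{n+1}$, whose component normal to the Milnor fibers is linear. It allows us to impose jet conditions at the singular point, to let these conditions collide, and to construct an inverse of the PSS map without resolving the singularity.

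Section \ref{sec:prelim} contains two estimates and the definition of $\Conf_\mm$. Sections \ref{sec:contact} and \ref{sec:floer} construct the operations on the two sides. In Section \ref{sec:additive} we define $\Psi_m$ and show that it is bijective. In Section \ref{sec:products} we prove Theorem \ref{main} and Corollary \ref{positivity}, and we extend the theorem to functions on complete intersections.

\section{Preliminaries on fibers and polynomials}\label{sec:prelim}

We write $N=n+1$ and $\imath=\sqrt{-1}$. Homology has integer coefficients.

\subsection{Two estimates}
Near the origin, $df$ does not vanish where $f\ne0$. At such a point let $\nn$ be the vector orthogonal to $\ker df$ with $df(\nn)=1$. For a vector $v$ put $v^\perp=df(v)\nn$ and $v^\parallel=v-v^\perp$.

\begin{lemma}\label{loj}
There is $\alpha\in(0,1)$ with the following property. For every $\kappa>0$ there is $\eps>0$ such that
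\[
|f\nn|\le|f|^\alpha\quad\text{and}\quad|x^\perp|\le\kappa|x|+|f|^\alpha
\]
at every point $x$ with $|x|\le\eps$ and $f(x)\ne0$.
\end{lemma}

\begin{proof}
By the {\L}ojasiewicz gradient inequality, $|f\nn|\le|f|^{2\alpha}$ near $0$ for some rational $\alpha\in(0,1)$. This gives the first bound. Suppose that the second fails arbitrarily close to $0$. The curve selection lemma gives a real analytic curve $x(v)$ with $x(0)=0$, along which $|x^\perp|>\kappa|x|$ and $0<|f|^\alpha<|x|$ for $v>0$. If $d\geq1$ is its order, then $vx'-d\cdot x=o(|x|)$. On the other hand,
\[
(vx')^\perp=v(f\circ x)'\,\nn=O(|f\nn|)=O(|x|^2).
\]
Hence $x^\perp=o(|x|)$, a contradiction.
\end{proof}

The next estimate is uniform in the position of the roots of $q$. This matters because we will let the roots collide.

\begin{lemma}\label{green}
For every $\bar m\ge1$ there is a constant $C_0$ with the following property. Let $q$ be a polynomial of degree $m\in[1,\bar m]$ and let $0<c\le1/(2\bar m)$. Let $U:\C\to\C^N$ be continuous, and smooth away from the roots of $q$. If $U/|q|^c$ is bounded and $|\partial U/\partial\bar t|\le E\,|q|^c|q'/q|$, then $|U|\le C_0c^{-1}E\,|q|^c$.
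\end{lemma}

\begin{proof}
After an affine change of variable, it suffices to estimate $U(1)$ when $0$ is a root nearest to $1$. The roots $a_1,\dots,a_m$ then satisfy $|a_j-1|\ge1$, so $|q(t)/q(1)|\le|t|(2+|t|)^{m-1}$. We have $U(0)=0$, and $U$ grows sublinearly. The Cauchy--Pompeiu formula for $U(1)-U(0)$ therefore gives
\[
|U(1)|\le\frac{E|q(1)|^c}{\pi}\sum_{j=1}^m\int_\C\frac{|t|^{c-1}(2+|t|)^{c(m-1)}}{|t-1|\,|t-a_j|}\,dA.
\]
Up to constants depending only on $\bar m$, the integrand is at most $|t|^{c-2}+|t-a_j|^{c-2}$ for $|t|\le\frac12$, at most $|t-1|^{-1}$ for $|t-1|\le\frac12$, and at most $(1+|t|)^{-3/2}|t-a_j|^{-1}$ elsewhere. The first region contributes $O(1/c)$ and the other two contribute $O(1)$, uniformly in $a_j$.
\end{proof}

\subsection{Framed configurations}

\begin{definition}\label{def:conf}
Let $\mm=(m_1,\dots,m_r)$ be a tuple of positive integers with sum $m$. The manifold $\Conf_\mm$ consists of the tuples $\beta=(t_i,\lambda_i)_{i=1}^r$, where $t_1,\dots,t_r\in\C$ are distinct and $\lambda_i^{m_i}=\prod_{j\ne i}(t_i-t_j)^{m_j}$. We put
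\[
q_\beta=\prod_i(t-t_i)^{m_i},\qquad p_\beta=\prod_i(t-t_i).
\]
\end{definition}

The framing $\lambda_i$ determines a local coordinate $y_i=\lambda_i(t-t_i)+\cdots$ at $t_i$ with $y_i^{m_i}=q_\beta$. Near infinity we use the coordinate $y_\infty=t+O(1)$ with $y_\infty^m=q_\beta$. For $w>0$ let $w\beta=(wt_i,w^{(m-m_i)/m_i}\lambda_i)_i$. The polynomials $q_{w\beta}$ and $p_{w\beta}$ extend to $w=0$, where they equal $t^m$ and $t^r$.

For $r=2$, the \emph{standard configuration} is $t_1=0$, $t_2=1$, $\lambda_1=e^{\pi\imath m_2/m_1}$, $\lambda_2=1$. Its three coordinates $y_1,y_2,y_\infty$ come from a single branch of $\log q_\beta$ on the upper half-plane.

\section{Operations on the contact loci}\label{sec:contact}

Collisions are easier to describe when the length of the jets is additive in $m$. We therefore set
\[
V_m=(t\C[t]/t^{2m})^N,\qquad \Y_m=\{\gamma\in V_m\mid f(\gamma)\equiv t^m\bmod t^{2m}\}.
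\]
The group $\bmu_m$ acts on $\X_m$ and $\Y_m$ by rescaling $t$.

\begin{lemma}\label{stabilize}
There is a $\bmu_m$-equivariant isomorphism $\Y_m\times\C^{m-1}\cong\X_m\times\C^{N(m-1)}$, with linear actions on the affine factors. Hence
\[
\HBM_{j+n(2m+1)}(\X_m)\cong\HBM_{j+n(4m-1)}(\Y_m).
\]
\end{lemma}

\begin{proof}
The product $\X_m\times\C^{N(m-1)}$ is the set of $\gamma\in V_m$ such that $f(\gamma)\equiv t^m(1+a(t))$ for some polynomial $a$ of degree less than $m$ with $a(0)=0$. Send a pair $(\gamma,a)$ with $\gamma\in\Y_m$ to $\gamma\big(t(1+a(t))^{1/m}\big)$. The inverse reads $a$ from the value of $f$ and undoes the substitution. Both maps commute with rescaling $t$ by $\bmu_m$.
\end{proof}

We use this identification from now on, and we call $j$ the \emph{degree} of a class. For $\beta\in\Conf_\mm$ and $w\ge0$, put $q=q_{w\beta}$, $p=p_{w\beta}$ and
\[
\Y_{w\beta}=\{\gamma\in(p\,\C[t]/q^2)^N\mid f(\gamma)\equiv q\bmod q^2\}.
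\]
The equations are polynomial, because $q^2$ divides $p^{2m}$. We identify $(p\,\C[t]/q^2)^N$ with $\C^{N(2m-r)}$ by writing $\gamma$ as $p$ times a vector of polynomials of degree less than $2m-r$. For $w>0$, the Chinese remainder theorem and the coordinates $y_i$ give
\begin{equation}\label{factor}
\Y_{w\beta}\cong\Y_{m_1}\times\dots\times\Y_{m_r}.
\end{equation}
For $w=0$ we obtain the closed subset $\Y_m^{(r)}\subset\Y_m$ of jets divisible by $t^r$.

Let $B\subset\Conf_\mm$ be a compact polyhedron, and let $\Y_{[0,1]\times B}$ be the total space of this family over $[0,1]\times B$. By \eqref{factor}, the part where $w>0$ is a product with $(0,1]$, so its Borel--Moore homology vanishes. Thus the inclusion of the part where $w=0$ induces an isomorphism. We obtain maps
\begin{equation}\label{sp}
\HBM_\bullet\Big(B\times\prod_i\Y_{m_i}\Big)\xrightarrow{\ w=1\ }\HBM_\bullet(\Y_{[0,1]\times B})\xleftarrow[\ \sim\ ]{\ w=0\ }\HBM_\bullet(B\times\Y_m^{(r)})\longrightarrow\HBM_\bullet(\Y_m),
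\end{equation}
all of them proper push-forwards. They are compatible with enlarging $B$.

\begin{definition}
The \emph{fusion operation} of a class $\Gamma\in H_d(\Conf_\mm)$ sends $a_1\otimes\dots\otimes a_r$ to the image of $\Gamma\times a_1\times\dots\times a_r$ under \eqref{sp}, where $B$ is any compact polyhedron carrying $\Gamma$. It has degree $d-(r-1)n$. The \emph{fusion product} $*$ is the operation of the standard configuration.
\end{definition}

For $r=1$ we have $\Conf_{(m)}=\C\times\bmu_m$, and the operations give the action of $\bmu_m$.

\section{Floer homology of the Milnor fibration}\label{sec:floer}

Fix $\bar m\geq1$ and consider only integers $m\le\bar m$. Take $\alpha$ and $C_0$ from Lemmas \ref{loj} and \ref{green}. Put $\kappa=1/(4C_0)$ and take a small $\eps$ as in Lemma \ref{loj}. Then choose
\[
0<c<\min\{\alpha,1/(2\bar m)\},\qquad 1-1/\bar m<b<1,
\]
and finally a small $\delta>0$. The choice of $b$ ensures that
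\begin{equation}\label{bchoice}
2m-1<(1+b)m<2m\qquad\text{for }1\le m\le\bar m.
\end{equation}

\subsection{The extended Floer equation}
A \emph{profile} is a smooth function $\tau:\R\to\R$ with $|\tau'|\le1$ which, near each of $\pm\infty$, is either constant or of slope $1$. Let $q$ be a monic polynomial of degree $m$. Away from its roots write
\[
q=e^{s+\imath\theta},\qquad f_\tau=e^{\tau(s)+\imath\theta}.
\]
The \emph{active region} $\Sigma\subset\C\setminus q^{-1}(0)$ is the support of $1-\tau'(s)$. We require $e^{\tau}\le\delta$ on $\Sigma$. We use Hamiltonians
\begin{equation}\label{ham}
H=\tfrac c2|x|^2+K(t,x),\qquad|\nabla K|\le\kappa c|x|+e^{\alpha\tau}\quad\text{for }t\in\Sigma,
\end{equation}
where the gradient is taken in $x$. A neighborhood of a root or of infinity on which $\tau$ is constant is called an \emph{end}. On an end, $K$ must depend only on $x$ and on the argument of the coordinate $y_i$ or $y_\infty$.

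For a map $u$ into $\C^N$ put $\zeta=f(u)/f_\tau-1$. A \emph{solution} is a smooth map $u$ which is holomorphic outside $\Sigma$, and which on $\Sigma$ satisfies $|u|\le\eps$, $|\zeta|\le\frac12$ and
\begin{equation}\label{floer}
(\partial_s+\imath\partial_\theta)u=-(1-\tau')\Big((\nabla H)^\parallel+\big(f(u)+bf_\tau\zeta\big)\nn\Big).
\end{equation}
We read \eqref{floer} as a formula for $\partial u/\partial\bar t=\frac12\overline{(q'/q)}\,(\partial_s+\imath\partial_\theta)u$, so it makes sense at the critical points of $q$. A solution with $\zeta\equiv0$ is called a \emph{section}.

Everything below rests on two consequences of \eqref{floer}. First, applying $df$ gives $(\partial_s+\imath\partial_\theta)\zeta=-b(1-\tau')\zeta$. Therefore
\begin{equation}\label{normal}
g=e^{b(s-\tau)}q\,\zeta\quad\text{is holomorphic wherever }|u|\le\eps.
\end{equation}
Where $\tau(s)=s$ we have $g=f(u)-q$.

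Second, put $U=e^{c(s-\tau)}u$ and $\|u\|=\sup_\Sigma e^{-c\tau}|u|=\sup_\Sigma|U|/|q|^c$. This number is finite. On $\Sigma$ we have
\[
(\partial_s+\imath\partial_\theta)U=e^{c(s-\tau)}(1-\tau')\Big(cu^\perp-(\nabla K)^\parallel-\big(f(u)+bf_\tau\zeta\big)\nn\Big).
\]
Lemma \ref{loj} gives $|\partial U/\partial\bar t|\le(2\kappa c\|u\|+C\delta^{\alpha-c})|q|^c|q'/q|$. Suppose that $W:\C\to\C^N$ is continuous, that $W/|q|^c$ is bounded, and that $\partial W/\partial\bar t$ equals $\partial U/\partial\bar t$ on $\Sigma$ and vanishes elsewhere. Then Lemma \ref{green} yields
\begin{equation}\label{apriori}
|W|\le\big(\tfrac12\|u\|+C_1\delta^{\alpha-c}\big)|q|^c,
\end{equation}
where $C_1$ is independent of $q$, $\tau$ and $\delta$. We take $\delta$ so small that $C_1\delta^{\alpha-c}\le\frac18$ and $\delta^c<\eps/4$.

\begin{lemma}\label{confine}
Let $\tau$ be constant near $+\infty$, and let $u$ be a solution on $\C\setminus q^{-1}(0)$. Assume one of the following.
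\begin{enumerate}[(i)]
\item The profile is constant near $-\infty$.
\item We have $\tau(s)=s$ near $-\infty$, the map $u$ extends holomorphically by $0$ over the roots of $q$, and $f(u)\equiv q\bmod q^2$.
\end{enumerate}
Then $u$ is a section, and $|u|\le2C_1\delta^\alpha\le\delta^c$ everywhere.
\end{lemma}

\begin{proof}
By the maximum principle, $|u|\le\eps$ also outside $\Sigma$. On every end, $g=O(|q|^{1+b})$. By \eqref{bchoice} and \eqref{normal}, in both cases $g$ is a polynomial of degree less than $2m$ that is divisible by $q^2$. So $g=0$. Now apply \eqref{apriori} to $W=U$. It gives first $\|u\|\le2C_1\delta^{\alpha-c}$, and then the stated bound, since $e^\tau\le\delta$ everywhere.
\end{proof}

\subsection{Floer homology and its operations}\label{ss:hf}
Take $\tau\equiv\log\delta$. For sections, \eqref{floer} becomes
\[
\partial_su+\imath\big(\partial_\theta u-\imath f\nn-\imath(\nabla H)^\parallel\big)=0.
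\]
The vector $\imath f\nn$ generates the symplectic parallel transport of the Milnor fibration, and $\imath(\nabla H)^\parallel$ is the Hamiltonian vector field of $H$ on the fibers. So this is the usual Floer equation for sections of the pull-back of the Milnor fibration by $\delta q/|q|$.

For $q=t^m$ we call the sections \emph{trajectories}, and those that do not depend on $s$ \emph{orbits}. The orbits are the fixed points of $\varphi^m$ perturbed by $H$. By Lemma \ref{confine}, all trajectories stay away from the boundary of the fibers. For generic small $K$ the orbits are nondegenerate and the trajectories are regular \cite{FHS}. Since the fibers are exact, the usual construction gives a complex. It is generated by the orbits, and its differential counts trajectories from $s=-\infty$ to $s=+\infty$ with the signs of \cite{FH}. An orbit $\eta$ has degree $-\CZ(\eta)$, where the Conley--Zehnder index is computed with the fiberwise volume form $dz_0\wedge\dots\wedge dz_n/df$. We denote the homology by $\HF_\bullet(\varphi^m,+)$. The conventions are those of \cite{FP,BL}; for the identity of a fiber $M$ they give $H_{\bullet+n}(M)$.

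For $\beta\in\Conf_\mm$ take $q=q_\beta$. We get a flat fibration over $\C\setminus\{t_1,\dots,t_r\}$. The coordinates $y_i$ and $y_\infty$ identify its ends with the fibrations used for $\varphi^{m_i}$ and $\varphi^m$. The \emph{Floer operation} of a cycle in $\Conf_\mm$ counts the rigid pairs $(\beta,u)$, where $\beta$ lies on the cycle and $u$ is a section with inputs at the $t_i$ and output at infinity. The standard configuration gives the pair-of-pants product, cf.\ \cite{Sch,Se15}.

Lemma \ref{confine}(i) holds for all $q$, all Hamiltonians \eqref{ham}, and all profiles that are constant near $\pm\infty$. Hence it also applies to the continuation maps that change $\delta$ or $K$ in either direction, and to the usual homotopies between their compositions. A small change of $c$ can be absorbed in $K$. Decreasing $\eps$ does not change the sections when $\delta$ is small, and $b$ plays no role for sections. So the groups and the operations do not depend on any of our choices, including $\bar m$.

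\begin{proposition}\label{isolated}
If $f$ has an isolated singularity, these groups and operations are the usual ones of a compactly supported exact monodromy.
\end{proposition}

\begin{proof}
In the shell $S=\{\eps/4\le|x|\le\eps\}$ the fibers of $f$ form a smooth family over a whole disk. Gray stability and the Liouville flow trivialize a collar of their boundaries over this disk, preserving the Liouville forms and moving the boundaries by $O(\delta)$. In the collar, parallel transport over $|f|=\delta$ is generated by a Hamiltonian that is $O(\delta)$ in $C^\infty$. Cutting it off produces the compactly supported monodromy.

We make two more changes in $\{|x|>\eps/2\}$. We replace $|x|^2/2$ by a function without fiberwise critical points in $S$ which, near the boundary, is an increasing affine function of the Liouville coordinate. We replace $\imath$ by a compatible almost complex structure that is cylindrical near the boundary. We take $K$ supported in $\{|x|<\eps/4\}$ and as small as we like. For small $c$ these are the usual Floer data. They can be chosen to converge on $S$, as $\delta\to0$, to autonomous data on $f^{-1}(0)\cap S$. The limiting Hamiltonian vector field is $c$ times a fixed nowhere vanishing field. So for small $c$ it has no closed orbit of period at most $2\pi\bar m$ in $S$, and it moves points by less than $\eps/4$ in that time.

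It suffices to show that, for small $\delta$, no section for the new data meets $\{|x|\ge\eps/2\}$, when $\beta$ ranges over a compact set. For orbits this follows by passing to the limit. Thus the orbits are the old ones. They are $O(\delta^\alpha)$ in $C^1$, so their actions tend to zero. The connection is flat up to the term $K$, so the energies of all the sections to be counted tend to zero too.

Viewed as maps into $\C^N$, these sections satisfy $|du|^2\le C(u^*\omega_{\mathrm{std}}+1)$ as densities, for metrics that are cylindrical on the ends, with $C$ independent of $\delta$. By the isoperimetric inequality, the Dirichlet integral $D(\rho)$ on a small disk of radius $\rho$ satisfies $D\le C(\rho D'+\rho^2)$. Morrey's lemma shows that the sections are equicontinuous. Suppose that a sequence of them, with $\delta\to0$, meets $\{|x|\ge\eps/2\}$. After translating along an end if necessary, we get a limit that also meets this set. The energies tend to zero, so inside $S$ the limit follows the limiting Hamiltonian flow with time $\theta$. A loop in a level set of $|q|$ then gives a closed orbit in $S$ of period at most $2\pi\bar m$, which is impossible.
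\end{proof}

\subsection{Counting solutions}\label{ss:count}
We will count solutions that need not be sections. They converge to orbits on the ends, they may depend on parameters, and their Taylor or Laurent coefficients satisfy constraints. We call such a problem \emph{confined} if its solutions satisfy, with a uniform margin, all the inequalities imposed on them, in particular $|u|\le\eps$ and $|\zeta|\le\frac12$ on $\Sigma$. We use the standard theory of Fredholm operators, gluing and orientations for Cauchy--Riemann equations with cylindrical ends \cite{Sch,Sa,FH}. Let us check that it applies to confined problems.

\emph{Linearization.} Let $\tau$ be constant. Along a section, the linearization of \eqref{floer} preserves $\ker df$, where it is the usual Floer operator. On the quotient it is the complex linear operator $\partial_s+\imath\partial_\theta+b$ acting on $\zeta$. By \eqref{bchoice} and \eqref{normal}, this operator is Fredholm on $\C\setminus q^{-1}(0)$, and it computes the cohomology of $\mathcal O(-1)$ on $\mathbb P^1$. So it is invertible. It follows that the full asymptotic operators have no imaginary spectrum, which is what Fredholm theory and exponential decay require. It also follows that a regular section is a regular solution with the same determinant line, compatibly with gluing. By Lemma \ref{confine}(i), counting solutions gives exactly the differential and the operations of \S\ref{ss:hf}. The same argument applies to continuation maps.

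\emph{Compactness.} The right-hand side of \eqref{floer} has order zero, and on $\Sigma$ the values of $u$ lie in a compact subset of $\{f\ne0\}$. Elliptic estimates therefore bound all derivatives, in cylindrical coordinates on ends and necks, and there is no bubbling. A limit of translates along an end or a long neck is a trajectory by Lemma \ref{confine}(i). It has bounded action, so it joins two orbits. There are finitely many orbits, all nondegenerate, and the action is strictly monotone along nonconstant trajectories. Hence every sequence of solutions has a subsequence that converges to a broken solution with finitely many pieces.

\emph{Transversality.} The problems of \S\ref{ss:hf} are regular for generic $K$. In the other problems we add to \eqref{floer} a small generic inhomogeneous term with compact support in the interior of $\Sigma$. This suffices, because an element of the cokernel of the universal linearization vanishes on an open subset of each component of the domain, and so it vanishes by unique continuation. We also replace continuous constraint chains by nearby smooth chains in the ambient manifold. By the compactness above, sufficiently small perturbations of a confined problem are confined.

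Consequently, the rigid solutions of a confined problem define a chain map, and a confined one-parameter family defines a chain homotopy. Confinement only has to be checked before perturbing.

\section{Comparing homologies}\label{sec:additive}

\subsection{The PSS map}\label{ss:pss}
Let $\tau^+$ be a nondecreasing profile equal to $s$ for $s\le\log\delta-1$ and to $\log\delta$ for $s\ge\log\delta+1$. Let $(w,\beta)\in[0,\infty)\times\Conf_\mm$, $q=q_{w\beta}$ and $p=p_{w\beta}$. A \emph{plane} is a solution $u:\C\to\C^N$ for $q$ and $\tau^+$ which is holomorphic and divisible by $p$ near the roots, and which converges to an orbit at infinity. Its \emph{jet} is
\[
\ev(u)=u\bmod q^2\ \in\ \C^{N(2m-r)}.
\]
The equation, the divisibility condition and the jet depend smoothly on $(w,\beta)$, also at $w=0$.

Let $P\subset[0,\infty)\times\Conf_\mm$ be a compact polyhedron, and let $\Y_P$ be the total space of the family $\Y_{w\beta}$ over $P$. By the Cauchy formula, the jets of all planes over $P$ satisfy $|\ev(u)|\le R-1$ for some $R$. Map a class in $\HBM_\bullet(\Y_P)$ to the homology of $\Y_P$ relative to $\{|\gamma|\ge R\}$, and represent it by a relative cycle. Count the rigid planes whose parameter and jet lie on this cycle. The problem is confined by Lemma \ref{confine}(ii), and so is the problem given by a homology between two cycles. We obtain a homomorphism
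\[
\Psi_P:\HBM_\bullet(\Y_P)\longrightarrow\HF(\varphi^m,+),
\]
compatible with inclusions of parameter sets. For $q=t^m$ and $p=t$ we denote it by $\Psi_m$.

Gluing a continuation cylinder to a plane only changes $\tau$ and $K$, and Lemma \ref{confine}(ii) confines any homotopy of these data. It also confines a homotopy of $b$, during which the trajectories do not change. Hence $\Psi_m$ does not depend on the choices of Section \ref{sec:floer}.

For the rest of this section, $q=t^m$ and $k=2m-1$.

\begin{lemma}\label{shift}
The map $\Psi_m$ sends $\HBM_{j+n(4m-1)}(\Y_m)$ to $\HF_j(\varphi^m,+)$.
\end{lemma}

\begin{proof}
The asymptotic operator at an orbit $\eta$ of degree $j$ is block triangular, so we may deform it to the sum of its diagonal blocks. In the variable $f(u)-f_\tau$ and the time $\arg t$, the normal block is a rotation with speed $(1+b)m\in(k,k+1)$. Its Conley--Zehnder index is $2k+1$. The total index in the standard trivialization of $\C^N$ is therefore $-j+2k+1$. Planes vanish at $0$, so those converging to $\eta$ form a space of virtual dimension $-j+2k+1-N$. Since $\dim_\R V_m=2Nk$, a cycle cuts out rigid planes when its dimension is $j+n(2k+1)$.
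\end{proof}

\subsection{Two estimates on Laurent series}
Let $\Phi:V_m\to t\C[t]/t^{2m}$ be the map $\gamma\mapsto f(\gamma)-t^m$, so that $\Y_m=\Phi^{-1}(0)$. We split a Laurent series $x=\sum x_jt^j$ with coefficients in $\C^N$ according to degree,
\[
x=x_{\le0}+x_{[1,k]}+x_{>k},\qquad x_{>0}=x_{[1,k]}+x_{>k},
\]
and we view $x_{[1,k]}$ as an element of $V_m$. Put $|x|_\sigma=\sum|x_j|\sigma^j$ and $\sigma_+=(\delta/e)^{1/m}$. Solutions for $\tau^+$ are holomorphic where $|t|<\sigma_+$.

\begin{lemma}\label{outer}
For every $\sigma\in(0,\sigma_+/2]$ there is $\varrho_0>0$ with the following property. Let $u$ be a solution for $\tau^+$ on $\{|t|\ge\sigma\}$, and let $x$ be its Laurent series on $\{\sigma\le|t|\le\sigma_+\}$. Assume that $|x_{\le0}|_\sigma\le\varrho_0$ and $|\Phi(x_{[1,k]})|\le\varrho_0$. Then $|u|\le\delta^c$ and $|\zeta|\le\frac14$ on $\Sigma$, and $|x_j|\le\delta^c\sigma_+^{-j}$ for all $j>0$. In particular $|x_{>0}|_\sigma\le\delta^c$.
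\end{lemma}

\begin{proof}
The function $W=U-x_{\le0}$ extends over the disk $|t|\le\sigma$ as $x_{>0}$, so it satisfies \eqref{apriori}. If $\varrho_0(e/\delta)^c\le\frac18$, we get $\|u\|\le\frac12$ and $|W|\le\frac38|q|^c$. This gives $|u|\le\delta^c$ for $|t|\ge\sigma$, and the Cauchy estimates give the bounds on $x_j$.

The function $g$ is now holomorphic on $\{|t|\ge\sigma\}$, and $g=O(|q|^{1+b})$. So it has no terms of degree greater than $k$. On the circle $|t|=\sigma$ we have
\[
g=f(x)-t^m=f(x_{>0})-t^m+O(\varrho_0).
\]
The part of degree at most $k$ of $f(x_{>0})-t^m$ is $\Phi(x_{[1,k]})$. Hence $g$ is $O(\varrho_0)$ in $L^2$ of this circle, and $|g|\le C\varrho_0|t|^k$ for $|t|\ge\sigma_+$. On $\Sigma$ we conclude that $|\zeta|\le|g|\,|q|^{-1-b}\le C'\varrho_0$, where $C'$ depends on $\delta$ and $\sigma$ but not on $u$.
\end{proof}

\begin{lemma}\label{inner}
Fix $\sigma>0$. Let $\delta'>0$ be small, and let $\tau$ be a nondecreasing profile equal to $s$ for $s\ge\log\delta'+1$. Let $u$ be a solution for $\tau$ on $\{0<|t|\le\sigma\}$, and let $x$ be its Laurent series near $|t|=\sigma$. Assume that $|x_{>0}|_\sigma\le\eps/2$. If $\tau(s)=s+\ell$ near $-\infty$, assume also that $u$ extends holomorphically with $u(0)=0$, and that its jet in the coordinate $e^{\ell/m}t$ lies in $\Y_m$. Then the four quantities
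\[
\sup_\Sigma|u|,\qquad\sup_\Sigma|\zeta|,\qquad|x_{\le0}|_\sigma,\qquad|\Phi(x_{[1,k]})|
\]
tend to zero with $\delta'$, uniformly in $u$, $K$ and $\tau$.
\end{lemma}

\begin{proof}
Put $\sigma_-=(e\delta')^{1/m}$, so that $\Sigma\subset\{|t|\le\sigma_-\}$. The function $W=U-x_{>0}$ extends to $\{|t|\ge\sigma\}$ as $x_{\le0}$. It satisfies \eqref{apriori} with $e\delta'$ in place of $\delta$. On $\Sigma$ we have $|x_{>0}|/|q|^c\le\eps\sigma^{-1}\sigma_-^{1-cm}$, which tends to zero. Hence $\|u\|\to0$ and $\sup_\Sigma|u|\to0$. By \eqref{apriori} again, $x_{\le0}$ tends to zero on the circle $|t|=\sigma_-$. Therefore $|x_{\le0}|_\sigma\to0$.

It follows that $|u|\le\eps$ on the whole punctured disk. So $g$ is holomorphic there, and it is uniformly bounded on $|t|=\sigma$. It vanishes to order $2m$ at the origin, either by \eqref{bchoice} or by the assumption on the jet. The Schwarz lemma gives $|g|\le C|q|^2$, with $C$ independent of $\delta'$. On $\Sigma$ we obtain
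\[
|\zeta|\le Ce^{(1-b)s+b\tau}\le Ce\delta'.
\]
Finally, $f(x)-t^m=g$ has no terms of degree at most $k$. Comparing it with $f(x_{>0})-t^m$ on $|t|=\sigma$ gives $\Phi(x_{[1,k]})=O(|x_{\le0}|_\sigma)$.
\end{proof}

\subsection{Inverting the PSS map}

\begin{proposition}\label{bijective}
The map $\Psi_m$ is an isomorphism.
\end{proposition}

\begin{proof}
With $\delta$ fixed, we choose $R$, $\sigma$, $\varrho$ and $\delta'$ in this order. Consider
\[
T=\{\gamma\in V_m\mid|\gamma|\le R,\ |\Phi(\gamma)|\le\varrho\},\qquad\partial_RT=T\cap\{|\gamma|=R\}.
\]
Take $R$ large, and in particular larger than the bound on $|x_{[1,k]}|$ given by Lemma \ref{outer}. That bound depends only on $\delta$. Take $\sigma\le\sigma_+/2$ such that $|\gamma|_\sigma\le\eps/2$ whenever $|\gamma|\le R$. Then take $\varrho\le\varrho_0$ small. By the conic structure of $\Y_m$ at infinity and semialgebraic triviality \cite[\S9.3]{BCR}, the natural map
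\[
\iota:\HBM_\bullet(\Y_m)\longrightarrow H_\bullet(T,\partial_RT)
\]
is an isomorphism. By Sard's theorem we may assume that $T$ is a manifold with corners. Finally, take $\delta'\ll\delta$ so small that the four quantities in Lemma \ref{inner} are less than $\min\{\eps/4,1/4,\varrho/2\}$.

Choose a Morse--Smale gradient flow on $T$ which enters transversely through $|\Phi|=\varrho$ and leaves transversely through $\partial_RT$. Its Morse complex computes $H_\bullet(T,\partial_RT)$. The stable manifolds stay away from the exit face, and the unstable manifolds stay away from the entrance face. Write $\HF(\delta)$ and $\HF(\delta')$ for the Floer homology of $\varphi^m$ computed at the two radii.

\smallskip
\emph{Step 1. Two maps.} Define $\Psi':H_\bullet(T,\partial_RT)\to\HF(\delta)$ by counting planes whose jet lies in an unstable manifold. By Lemma \ref{outer}, this problem is confined and the jets stay away from the exit face.

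Let $\tau^-$ be a nondecreasing profile equal to $\log\delta'$ for $s\le\log\delta'-1$ and to $s$ for $s\ge\log\delta'+1$. A \emph{reversed plane} is a solution for $\tau^-$ on $\C^\times$ which converges to an orbit at $0$, and whose Laurent series $x$ near infinity satisfies $x_{>k}=0$ and $x_{[1,k]}\in T$. Thus it has a pole of order at most $k$ at infinity. Define $\Upsilon:\HF(\delta')\to H_\bullet(T,\partial_RT)$ by counting reversed planes for which $x_{[1,k]}$ lies in a stable manifold. By Lemma \ref{inner}, this problem is confined and $x_{[1,k]}$ stays away from the entrance face.

\smallskip
\emph{Step 2. We have $\Upsilon\circ\Psi_m=\iota$, where $\Psi_m$ is computed at radius $\delta'$.} Glue a plane of radius $\delta'$ to a reversed plane along their ends. The result is a solution $u$ on $\C$ for a nondecreasing profile $\tau_\ell$, equal to $s$ for $s\ge\log\delta'+1$ and to $s+\ell$ wherever $\tau_\ell\le\log\delta'-1$. Here $\ell$ is large. We extend these profiles to a family of the same form for $\ell\in[0,\infty)$, with $\tau_0(s)=s$.

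The constraints are as follows. The map $u$ vanishes at $0$, and its jet in the coordinate $e^{\ell/m}t$ lies on a given cycle in $\Y_m$. Its Laurent series at infinity has $x_{>k}=0$, and $x_{[1,k]}$ lies in a stable manifold. Lemma \ref{inner} confines the whole family. The jets at $0$ are bounded in terms of $\delta'$ by the Cauchy formula, so we may use a relative cycle whose boundary they avoid.

For $\ell=0$ the map $u$ is a polynomial of degree at most $k$ that vanishes at $0$. These polynomials form a regular moduli space, and both evaluations identify it with $V_m$. So we are intersecting the cycle with the stable manifolds, which computes $\iota$.

\smallskip
\emph{Step 3. The composition $\Psi'\circ\Upsilon$ is the continuation map.} First consider a reversed plane and a plane joined by a gradient segment in $T$, which runs from $x_{[1,k]}$ to the jet of the plane. The segment cannot start near the entrance face, by Lemma \ref{inner}. It cannot finish near the exit face, by Lemma \ref{outer}. So it stays away from both faces, and the family is confined. When the length of the segment tends to infinity we get $\Psi'\circ\Upsilon$. At length zero we get the case $h=0$ of the following problem, which depends on $h\in[0,1]$.

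The unknowns are a solution $u^-$ for $\tau^-$ on $\{0<|t|\le\sigma_+\}$ and a solution $u^+$ for $\tau^+$ on $\{|t|\ge\sigma_-\}$, where $\sigma_-=(e\delta')^{1/m}$. On the common annulus we require
\begin{equation}\label{matching}
u^-=x_{\le0}+x_{[1,k]}+h\,x_{>k},\qquad u^+=h\,x_{\le0}+x_{[1,k]}+x_{>k}
\end{equation}
for some Laurent series $x$ with $|x_{>0}|_\sigma\le\eps/2$.

Cut $u^-$ near the inner circle of the annulus and $u^+$ near the outer circle. Then \eqref{matching} is a complex linear boundary condition on two half-cylinders. For $h=0$ it expresses the Fredholm problem that we already have. The terms containing $h$ restrict positive powers of $t$ to a smaller circle, and nonpositive powers to a larger circle. They are smoothing operators. So we have a smooth family of Fredholm problems with fixed ends, and \S\ref{ss:count} applies to it.

This family is confined. Indeed, Lemma \ref{inner} applies to $u^-$, and shows that $|x_{\le0}|_\sigma$ and $|\Phi(x_{[1,k]})|$ are less than $\varrho/2$. Then Lemma \ref{outer} applies to $u^+$, and gives $|x_{>0}|_\sigma\le\delta^c<\eps/4$ and $|x_{[1,k]}|<R$. In particular $x_{[1,k]}\in T$. Conversely, for $h=0$ the condition $x_{[1,k]}\in T$ implies $|x_{>0}|_\sigma\le\delta^c$ by Lemma \ref{outer}. So the two families do have the same solutions at their common endpoint.

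For $h=1$, the maps $u^\pm$ form a single solution on $\C^\times$, with a profile that rises from $\log\delta'$ to $\log\delta$. By Lemma \ref{confine}(i), every solution for this profile is a section, and it satisfies $|x_{>0}|_\sigma\le\delta^c$. So the count is the continuation map $\HF(\delta')\to\HF(\delta)$.

\smallskip
The continuation map is an isomorphism, so $\Upsilon$ is injective. By Step 2 it is also surjective, and $\Psi_m=\Upsilon^{-1}\circ\iota$ is an isomorphism.
\end{proof}

\section{Comparing products}\label{sec:products}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{stabilize} and \ref{shift} and Proposition \ref{bijective}, the maps $\Psi_m$ are isomorphisms with the stated shift. They do not depend on $\bar m$, so we may fix $\mm$ and take $\bar m\ge m$. Let $\Gamma$ be a cycle in a compact polyhedron $B\subset\Conf_\mm$, and let $a_i\in\HBM_\bullet(\Y_{m_i})$. For $w>0$, use \eqref{factor} to define
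\[
\psi(w)=\Psi_{\{w\}\times B}(\Gamma\times a_1\times\dots\times a_r)\in\HF(\varphi^m,+).
\]
The maps $\Psi_P$ are compatible with inclusions of parameter sets, so $\psi(w)$ does not depend on $w$. We compute it in two ways.

\emph{The points collide.} By the definition of \eqref{sp}, the class $\Gamma\times a_1\times\dots\times a_r$ at $w=1$ is homologous in $\Y_{[0,1]\times B}$ to a class $a\in\HBM_\bullet(B\times\Y_m^{(r)})$. The image of $a$ in $\HBM_\bullet(\Y_m)$ is the value of the fusion operation. We have $\psi(1)=\Psi_{\{0\}\times B}(a)$. At $w=0$ the equation is the one that defines $\Psi_m$, for every $\beta$. Moreover, the condition that $u$ be divisible by $t^r$ is part of the condition that its jet in $V_m$ lie in $\Y_m^{(r)}$. Hence $\psi(1)$ is the image under $\Psi_m$ of the value of the fusion operation.

\emph{The points separate.} Let $w\to\infty$. The nonzero critical values of $q_{w\beta}$ grow like $w^m$. So $y_i$ is a coordinate on a disk around $wt_i$ whose radius in this coordinate tends to infinity. On that disk $q_{w\beta}=y_i^{m_i}$. Thus, for a suitable choice of $K$, the equation and the jet condition there are exactly those that define $\Psi_{m_i}(a_i)$. The profile is constant outside these disks, and $q_{w\beta}(wt)=w^mq_\beta(t)$. So, after rescaling $t$, the equation on the rest of the plane is the one that defines the Floer operation of $\beta$. The framings agree, since $w$ is real and positive.

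In other words, the problem for $w\beta$ is obtained by gluing $r$ planes to the inputs of the surface of $\beta$, along necks of length $m\log w+O(1)$ in the variable $s$. The bound of Lemma \ref{confine} is uniform in $w$. The jets in the coordinates $y_i$ are uniformly bounded for $w\ge1$, by the Cauchy formula. Hence the family over $w\in[1,\infty)$ is confined. By compactness and gluing, $\psi(1)$ is the Floer operation of $\Gamma$ applied to $\Psi_{m_1}(a_1)\otimes\dots\otimes\Psi_{m_r}(a_r)$. The jet spaces and the normal operators are complex, so the only signs are the Koszul signs of the cross product.
\end{proof}

\begin{proof}[Proof of Corollary \ref{positivity}]
Take an $m$-separating log resolution $\mu$ of $f$ which is an isomorphism off $f^{-1}(0)$, and for which $\mu^{-1}(0)$ is a divisor. For a component $E$ of $\mu^{-1}(0)$, let $N_E$ be the order of $f$ along $E$ and let $\nu_E$ be the log discrepancy. Let $E^\circ$ be the complement in $E$ of the other components of the total transform. By \cite[\S2]{BFLN}, $\X_m$ is the disjoint union, over the $E$ with $N_E\mid m$, of the sets $\X_{m,E}$ of jets of arcs that lift to $E^\circ$. Each $\X_{m,E}$ has pure dimension $N(m+1)-m\nu_E/N_E-1$.

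Since $\nu_E/N_E\ge\lct$, the dimension in the statement is an upper bound for $\dim\X_m$. So the Borel--Moore homology in twice that dimension is free on the components of that dimension. Its Floer degree is $n+2m(1-\lct)$. These groups form a subring, because the product has degree $-n$.

After the base change $w=v^{m_1m_2}$, the trivialization \eqref{factor} is algebraic over $v\in\C^\times$. For subvarieties $Z_i\subset\Y_{m_i}$, the class $[Z_1]*[Z_2]$ is then the class of the fiber over $v=0$ of the closure of $\C^\times\times Z_1\times Z_2$; see \cite[\S10.1, \S19.2]{Fu}. This is an effective cycle whose support is the whole fiber. Hence the structure constants are nonnegative.

Now suppose that $\nu_E/N_E=\lct$. For $l\ge1$ and $m=lN_E$, let $Z_l\subset\Y_m$ be the preimage of $\X_{m,E}$. Let $\vartheta_l\ne0$ be the sum of the basis elements given by the components of its closure. A point of $Z_l$ is the jet of a polynomial arc. In suitable local coordinates $(x_1,x')$ on the resolution, with $f\circ\mu=x_1^{N_E}$, the lift of this arc has the form $\big(t^l(1+t^ma(t)),x'(t)\big)$. For $l\ge2$ put $q_w=t^{(l-1)N_E}(t-w)^{N_E}$ and
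\[
\gamma_w(t)=\mu\big(t^{l-1}(t-w)(1+q_w(t)a(t)),\,x'(t)\big).
\]
Then $f(\gamma_w)\equiv q_w\bmod q_w^2$. For small $w\ne0$, the jets of $\gamma_w$ at $0$ and $w$ lie in $Z_{l-1}$ and $Z_1$. So all of $Z_l$ lies in the special fiber, and $\vartheta_{l-1}*\vartheta_1-\vartheta_l$ is effective. By induction, $\vartheta_1^{\,l}-\vartheta_l$ is effective for all $l$. Thus $\vartheta_1$ is not nilpotent.
\end{proof}

\begin{example}
Let $f=xy$, so that $\varphi$ is a Dehn twist of an annulus. The components of $\Y_m$ are indexed by the orders $i,j\ge1$ of $x$ and $y$, with $i+j=m$. Let $\vartheta_{i,j}$ be their classes. The jets
\[
x=t^i(t-w)^{i'}\tilde x,\qquad y=t^j(t-w)^{j'}\tilde y,\qquad\tilde x\tilde y\equiv1\bmod t^{i+j}(t-w)^{i'+j'}
\]
form a closed subfamily that is smooth over the $w$-line. Hence $\vartheta_{i,j}*\vartheta_{i',j'}=\vartheta_{i+i',j+j'}$, and the ring of Corollary \ref{positivity} is the ideal $xy\,\Z[x,y]$. Compare the Floer-theoretic computations for Dehn twists in \cite{JYZ}.
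\end{example}

We finish by allowing the ambient space to be singular.

\begin{theorem}
Let $Z=V(f_1,\dots,f_l)\subset(\C^{n+1+l},0)$ be a complete intersection, and let $f$ be a holomorphic germ with $f(0)=0$. Assume that $df,df_1,\dots,df_l$ are linearly independent on $Z\setminus f^{-1}(0)$. Fix a sufficiently large integer $L$, and put $k=(L+1)m-1$. Let $\Y_m$ be the set of $k$-jets $\gamma$ of $Z$ centered at $0$ with $f(\gamma)\equiv t^m\bmod t^{k+1}$, and define the fusion operations with $q^{L+1}$ in place of $q^2$. If $\varphi$ is the monodromy of $f|_Z$, then there are isomorphisms
\[
\HBM_{\bullet+n(2k+1)}(\Y_m)\cong\HF_\bullet(\varphi^m,+),\qquad m\geq1,
\]
which take the fusion operations to the Floer operations.
\end{theorem}

\begin{proof}
Put $N=n+1+l$, $F=(f,f_1,\dots,f_l)$ and $\mathbf e=(1,0,\dots,0)$. Where $dF$ is surjective, let $G$ be its right inverse with image orthogonal to $\ker dF$, and put $v^\perp=G\,dF(v)$.

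Along an analytic curve $x(v)$ in $Z\setminus f^{-1}(0)$ that tends to $f^{-1}(0)$, the vector $fG\mathbf e=(x')^\perp f/(f\circ x)'$ tends to zero. By curve selection and the {\L}ojasiewicz inequality for subanalytic functions \cite{BM}, we have $|fG\mathbf e|\le|f|^{2\alpha}$ and $|G|\le|f|^{-L_0}$ on $Z\setminus f^{-1}(0)$ near $0$, for some $\alpha$ and $L_0$. The proof of Lemma \ref{loj} then bounds $x^\perp$ on $Z$. For large $L$, the {\L}ojasiewicz distance inequality shows that a point with $|F-f_\tau\mathbf e|\le|f_\tau|^L$ lies within $|f_\tau|^{3L_0+2}$ of $Z$. So, after decreasing $\alpha$, the bounds
\[
|f_\tau G\mathbf e|+|f_\tau|^L|G|\le|f_\tau|^\alpha,\qquad|x^\perp|\le\kappa|x|+|f_\tau|^\alpha
\]
hold at all such points of a small ball, for small $|f_\tau|$. They replace Lemma \ref{loj}.

Now put $\zeta=(F(u)-f_\tau\mathbf e)/f_\tau^L$, and replace the last term in the bracket of \eqref{floer} by
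\[
G\big(f_\tau\mathbf e+(L+b)f_\tau^L\zeta\big).
\]
Then \eqref{apriori} still holds, and so does the identity $(\partial_s+\imath\partial_\theta)\zeta=-b(1-\tau')\zeta$. Thus $g=e^{b(s-\tau)}q^L\zeta$ is holomorphic. It equals $F(u)-q\mathbf e$ where $\tau=s$, and it is $O(|q|^{L+b})$ on the ends, with $k<(L+b)m<k+1$. These are the properties of the equation used in Sections \ref{sec:floer} and \ref{sec:additive} and in the proof of Theorem \ref{main}. Those arguments apply with $q^{L+1}$ in place of $q^2$ and with $\Phi(\gamma)=F(\gamma)-t^m\mathbf e$. In Lemma \ref{shift} the normal block has index $(l+1)(2k+1)$, and the resulting shift is again $n(2k+1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES \textbf{67} (1988).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

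\bibitem{BL} J. de la Bodega and E. de Lorenzo Poza, \emph{The Arc-Floer conjecture for plane curves}, arXiv:2308.00051.

\bibitem{Bu} N. Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

\bibitem{BFLN} N. Budur, J. Fern\'andez de Bobadilla, Q. T. L\^e and H. D. Nguyen, \emph{Cohomology of contact loci}, J. Differential Geom. \textbf{120} (2022).

\bibitem{DL} J. Denef and F. Loeser, \emph{Lefschetz numbers of iterates of the monodromy and truncated arcs}, Topology \textbf{41} (2002).

\bibitem{FP} J. Fern\'andez de Bobadilla and T. Pe{\l}ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. \textbf{200} (2024).

\bibitem{FH} A. Floer and H. Hofer, \emph{Coherent orientations for periodic orbit problems in symplectic geometry}, Math. Z. \textbf{212} (1993).

\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. \textbf{80} (1995).

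\bibitem{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{JYZ} M. Jeffs, Y. Yao and Z. Zhao, \emph{Fixed point Floer cohomology and closed-string mirror symmetry for nodal curves}, arXiv:2307.08180.

\bibitem{KV} M. Kapranov and E. Vasserot, \emph{Vertex algebras and the formal loop space}, Publ. Math. IH\'ES \textbf{100} (2004).

\bibitem{LH} E. de Lorenzo Poza and J. Huang, \emph{Contact loci of semihomogeneous singularities}, arXiv:2506.18805.

\bibitem{Mc19} M. McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. \textbf{23} (2019).

\bibitem{Mc20} M. McLean, \emph{Floer cohomology and arc spaces}, seminar talk, June 2020. Slides at \url{https://www.math.stonybrook.edu/~markmclean/talks/FloerArcTalk.pdf}.

\bibitem{PSS} S. Piunikhin, D. Salamon and M. Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in Contact and symplectic geometry, Cambridge Univ. Press, 1996.

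\bibitem{Sa} D. Salamon, \emph{Lectures on Floer homology}, in Symplectic geometry and topology, IAS/Park City Math. Ser. 7, Amer. Math. Soc., 1999.

\bibitem{Sch} M. Schwarz, \emph{Cohomology operations from $S^1$-cobordisms in Floer homology}, Ph.D. thesis, ETH Z\"urich, 1995.

\bibitem{Se01} P. Seidel, \emph{More about vanishing cycles and mutation}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem{Se15} P. Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. \textbf{25} (2015).

\end{thebibliography}

\end{document}
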